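\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\mathbf q}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\ca}{\mathsf a}
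\newcommand{\cb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title{Quasipolynomial bounds for corners with polynomial side length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\in\Z[z]$ have degree at least $2$ and a root modulo every positive integer. We show that if $A\subseteq[N]^2$ contains no triple $(x,y),\ (x+P(z),y),\ (x,y+P(z))$ with $P(z)\neq0$, then
$$|A|\ll_P N^2\exp(-(\log N)^{c_P})$$
for some $c_P>0$. The condition on roots is necessary, and the bound is optimal apart from the value of $c_P$. This strengthens and extends theorems of Kravitz, Kuca, and Leng and of Shao and Wijaya. The main new ingredient is a counting lemma for sparse graphs weighted by the local densities of $P$.
\end{abstract}

\maketitle

\section{Introduction}

The Polynomial Szemer\'edi Theorem of Bergelson and Leibman \cite{BL} finds polynomial patterns in all dense subsets of $\Z^D$, but its ergodic proof does not say how much density is needed. When $D\geq2$, good bounds are known for very few patterns. The basic example is the corner $(x,y),\ (x+z,y),\ (x,y+z)$. Shkredov \cite{Sh} showed that corner-free subsets of $[N]^2$ have density $O((\log\log N)^{-c})$. Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS} improved this to $O(\exp(-(\log N)^c))$. Their bound has the right shape, since Behrend's construction \cite{Be} gives corner-free sets of density $\exp(-O(\sqrt{\log N}))$.

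For $P\in\Z[z]$, a \emph{$P$-polynomial corner} is a triple
$$(x,y),\quad (x+P(z),y),\quad (x,y+P(z)),$$
and it is \emph{nontrivial} if $P(z)\ne0$. If $P$ has no root modulo $q$, then $(q\Z)^2$ contains no such triple. We must therefore assume that $P$ is \emph{intersective}, meaning that it has a root modulo every positive integer. Frantzikinakis and Kuca \cite{FK} proved by ergodic methods that this condition suffices.

Bounds have been obtained for two families of polynomials. When $P$ has a simple integer root, Kravitz, Kuca, and Leng \cite{KKL} proved the density bound $O_P((\log\log\log N)^{-c})$. Inserting \cite{JLLOS} into their argument gives $O_P(\exp(-(\log\log N)^{c_P}))$; see \cite{Wi} and \cite[Section 1.1]{SW}. For $P(z)=z^k$, Shao and Wijaya \cite{SW} proved the bound $O_k(\exp(-(\log\log\log N)^{c_k}))$, answering a question of Peluse \cite[Problem 3.17]{Pe}. Our main result is a bound of Behrend's shape for every intersective polynomial.

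\begin{theorem}\label{thm:main}
Let $P\in\Z[z]$ be an intersective polynomial of degree $d\geq2$. If $A\subseteq[N]^2$ contains no nontrivial $P$-polynomial corner, then
$$|A|\ll_P N^2\exp(-(\log N)^{c_P})$$
for some constant $c_P>0$.
\end{theorem}

The theorem covers $z^2-1$ and $z^2$, as well as polynomials with no rational root such as $(z^2-2)(z^2-17)(z^2-34)$. It is an immediate consequence of the following counting result.

\begin{theorem}\label{thm:count}
Let $P$ be as in Theorem \ref{thm:main}. There is $C=C_P$ such that the following holds. If $\alpha\in(0,1/10)$, $N\geq\exp(\log(1/\alpha)^C)$, and $A\subseteq[N]^2$ has size at least $\alpha N^2$, then at least
$$\exp(-\log(1/\alpha)^C)N^{2+1/d}$$
triples $(x,y,z)$ give nontrivial $P$-polynomial corners in $A$.
\end{theorem}

Applying Theorem \ref{thm:main} to $\{(x,y)\in[2N]^2:y-x\in A\}$ gives a one-dimensional statement.

\begin{corollary}\label{cor:roth}
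Let $P$ be as in Theorem \ref{thm:main}. If $A\subseteq[N]$ contains no progression $x,\ x+P(z),\ x+2P(z)$ with $P(z)\ne0$, then $|A|\ll_P N\exp(-(\log N)^{c_P})$.
\end{corollary}

We mention some related work in one dimension. Progressions with common difference $P(z)$ were treated by Prendiville \cite{Pr} for $P(z)=z^k$, by Peluse, Sah, and Sawhney \cite{PSS} for $P(z)=z^2-1$, in \cite{KKL} for $P$ with a simple integer root, and by Altman and Sawhney \cite{AS} for $P(0)=0$. The papers \cite{Pr,AS} allow progressions of any length. The last three papers use transference: after a $W$-trick, they compare the polynomial count with a simpler count. For the two-point pattern $x,\ x+P(z)$, Green and Sawhney \cite{GS} proved a quasipolynomial bound for squares, and it was extended to intersective polynomials in \cite{Ad}. Power savings have since been announced \cite{OA}. The arithmetic level-$d$ inequality of \cite{GS} is the model for one of our tools.

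\subsection{Future directions}
We do not obtain an exponent independent of $P$. The dependence enters through the inverse theorem of \cite{KKL} and through our treatment of prime powers in Sections \ref{S:model} and \ref{S:moment}. It would be interesting to remove it. The best exponent is unknown even for linear corners.

\section{Proof strategy}

Let $A$ have density $\alpha$, and put $\ell\approx\log(1/\alpha)$. In the coordinates $x,y$, and $z=x+y+n$, a corner of side length $n$ is a triangle in a tripartite graph. We therefore need a lower bound for a sum
$$\sum_{x,y,z}f(x,y)g(y,z)h(x,z)\,\nu(z-x-y),$$
where $f,g,h$ are supported on three copies of $A$ and $\nu$ is supported on the values of $P$. The circle method suggests the model $\nu\approx\sum_q\chi_q$, where $\chi_q$ records the bias of $P$ at modulus exactly $q$. For $P(z)=z^2$ and an odd prime $p$, the function $\chi_p$ is the Legendre symbol.

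A $W$-trick removes the primes up to $w$ at the price of a modulus of size about $e^w$. The remaining terms with $q>1$ produce an additive error that decays at best like a power of $w$. Making this smaller than the number of corners forces $w$ to be at least a power of $1/\alpha$, and a logarithm is lost. We instead take $w=\ell^{O(1)}$ and show that the error is small \emph{relative} to the main term. There are three steps.

First, we choose $f,g,h$ and weights on the three vertex classes so that the graphs contain no excess of small complete bipartite graphs. This follows the plan of \cite{JLLOS}, from which we take the three weights on $x$, $y$, and $x+y$, the pseudorandomization of two of them, and relative sifting. We need the conclusion to survive restriction to \emph{every} residue class of modulus up to $e^T$, where $T$ may be chosen after the rank of the Bohr set has been bounded. We give a complete proof, organized around one extremal problem. This freedom also lets us place $z-x-y$ in a nonzero residue class on which $P$ is equidistributed, which is why simple integer roots are not needed.

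Second, we count with the model. Let $K_q(x,y)$ be the sum over $z$ of $gh\chi_q$. The function $f$ is sparse, so $L^2$-bounds for $\sum_qK_q$ do not suffice, and higher moments are spoiled by products in which the same primes recur. We prove a power saving for products $K_{q_1}\cdots K_{q_k}$ in which the $q_i$ have a large least common multiple. A sunflower-type argument then shows that, for all but a tiny set of $(x,y)$, only a small \emph{core} of primes matters. The core depends on $(x,y)$. Its primes can be handled by positivity, since the first step gives information in every residue class.

Third, we pass from the model to the values of $P$. Here additive errors are affordable. We use the inverse theorem of \cite{KKL} and, as in \cite{PSS,KKL}, test the difference of the two operators against its own dual function.

\subsection{Organization of the paper}
Section \ref{S:prelim} contains definitions and preliminaries. The first step occupies Section \ref{S:structure}. Section \ref{S:model} carries out the second step using a moment estimate, which is proved in Section \ref{S:moment}. Section \ref{S:finish} contains the third step and the proof of Theorem \ref{thm:count}. Arguments of a standard kind are placed in the appendices. Besides \cite[Theorem 1.2]{KKL}, the only substantial results that we quote are the exponential sum bounds of Weyl, Weil, and Bombieri.

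\section{Definitions and preliminaries}\label{S:prelim}

\subsection{Basic notation}
We write $[N]=\{0,\dots,N-1\}$, $e(t)=e^{2\pi it}$, and $\widehat\pi(\theta)=\sum_n\pi(n)e(\theta n)$. A \emph{measure} is a nonnegative summable function, and $|\pi|$ is its total mass. The mean of a periodic function $\psi$ is $\E\psi$, and its Fourier expansion is $\psi(t)=\sum_\theta\psi[\theta]e(\theta t)$. The denominator of a rational $\theta$ is $\den\theta$. The notation $a=e^{\pm t}b$ means $e^{-t}b\le a\le e^tb$.

We fix $P,\alpha,A$ as in Theorem \ref{thm:count}. After reflecting $A$ if necessary, we may assume that the leading coefficient of $P$ is positive. Put
$$\ell=\lceil\log(1/\alpha)\rceil+C_0,\qquad\tau=e^{-\ell/2},$$
where $C_0$ is a sufficiently large integer depending on $P$. The notation $o(1)$ refers to $\ell\to\infty$. Implied constants may depend on $P$ and on other fixed constants, except that those in exponents $O(\eps)$ are absolute.

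A quantity is \emph{moderate} if it is at most $\exp(\ell^{O(1)})$. It is \emph{negligible} if it is at most a moderate multiple of $\exp(-e^{\ell/3})+N^{-1/d}$. We assume that $N\geq\exp(\ell^{C'})$, where $C'$ is large in terms of all the exponents $O(1)$ below. Thus negligible quantities are smaller than the reciprocals of all the moderate quantities that occur.

\subsection{Grid counts}
For measures $\xi,\zeta$ and a bounded real function $h$, define
$$t_{j,k}(h;\xi,\zeta)=\int\Big(\int\prod_{i\le j}h(x_i,z)\,d\zeta(z)\Big)^kd\xi^j=\int\Big(\int\prod_{i\le k}h(x,z_i)\,d\xi(x)\Big)^jd\zeta^k.$$
Expanding the power and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\iint\Big(\int h(x,z)g(y,z)\,d\zeta(z)\Big)^kd\xi(x)\,d\eta(y)\le t_{2,k}(h;\xi,\zeta)^{1/2}\,t_{2,k}(g;\eta,\zeta)^{1/2}.
\end{equation}
The next lemma is the positivity argument of Kelley and Meka \cite{KM}, in the graph setting of \cite{KLoM}.

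\begin{lemma}\label{lem:lower}
Let $0<\gamma<1$ and $\gamma k\geq3$. Suppose that $g,h\geq0$ and that $|\xi|$, $|\eta|$, $|\zeta|$, $t_{2,k}(h;\xi,\zeta)$, and $t_{2,k}(g;\eta,\zeta)$ are at most $1$. Then the pairs $(x,y)$ with
$$\int h(x,\cdot)\,d\zeta\geq1-\gamma,\qquad\int g(y,\cdot)\,d\zeta\geq1-\gamma,\qquad\int h(x,\cdot)g(y,\cdot)\,d\zeta<1-10\gamma$$
have $\xi\otimes\eta$-measure at most $2^{3-\gamma k}$.
\end{lemma}

\begin{proof}
Restrict $\xi,\eta$ to the points satisfying the first two inequalities. Let $n$ be the largest odd integer not exceeding $\gamma k$. Put $H(x,x')=\int h(x,\cdot)h(x',\cdot)\,d\zeta$, and define $H_0$ in the same way from $h-1$. Bernoulli's inequality gives $H_0\le H-1+2\gamma\le\gamma H^{k/n}+2\gamma$, so $\|\max(H_0,0)\|_n\le3\gamma$. Since $\int H_0^n=t_{2,n}(h-1;\xi,\zeta)\geq0$, it follows that $\|H_0\|_{n-1}\le\|H_0\|_n\le4\gamma$. The same holds for $g$. By \eqref{eq:CS}, the function $\int(h-1)(g-1)\,d\zeta$ has $L^{n-1}$-norm at most $4\gamma$. It is less than $-8\gamma$ at the pairs in question, and Markov's inequality finishes the proof.
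\end{proof}

\subsection{Gauges}
We use exponential weights in place of Bohr sets. Let $1\le T\le\ell^{O(1)}$ be a parameter, to be chosen in Section \ref{S:finish}.

\begin{definition}
A \emph{gauge} $B=(\Theta,\lambda,M,W,v)$ consists of a finite set $\Theta\subset\R/\Z$, reals $\lambda\geq1$ and $0<M\le N$, a squarefree $W\in\N$, and an integer $v\geq0$. We set
$$\|n\|_B=|n|/M+\lambda\sum_{\theta\in\Theta}\|\theta n\|_{\R/\Z}\quad\text{if }W^v\mid n,$$
and $\|n\|_B=\infty$ otherwise. Let $\beta_B$ be the probability measure proportional to $e^{-\|n\|_B}$. The \emph{complexity} of $B$ is
$$\cx(B)=|\Theta|+\log\lambda+T^{-1}\big(\log(N/M)+\log W+v\big).$$
A gauge $B'$ \emph{refines} $B$ if $\Theta'\supseteq\Theta$, $\lambda'\geq\lambda$, $M'\le M$, $W\mid W'$, and $v'\geq v$. It is an \emph{$r$-refinement} if also $\cx(B')\le\cx(B)+r$. We write $B^+=(\Theta,e^\ell\lambda,e^{-\ell}M,W,v)$.

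A measure $\mu$ on $\Z$ is \emph{$B$-smooth} if $\mu(n+t)\le e^{\|t\|_B}\mu(n)$ whenever $\|t\|_B<\infty$. A measure on $\Z^2$ is $B$-smooth if this holds in each variable.
\end{definition}

All our gauges have complexity $\ell^{O(1)}$. Translates of $\beta_B$ are $B$-smooth, and a $B$-smooth measure is smooth for every refinement of $B$.

Map $n\in W^v\Z$ to $(n/M,(\lambda\{\theta n\})_{\theta\in\Theta})$, where $\{\cdot\}$ takes values in $[-1/2,1/2)$. By taking differences, we see that each unit box receives at most $e^{|\Theta|+1}\sum_ne^{-\|n\|_B}$ integers. Summing over boxes gives, for an absolute constant $C$,
\begin{equation}\label{eq:volume}
\int e^{\|n\|_B/2}\,d\beta_B\le C^{|\Theta|+1},\qquad\sum_ne^{-\|n\|_B}\geq(C\lambda)^{-|\Theta|-1}\frac M{W^v}.
\end{equation}
If $B'$ refines $B^+$, then $\|\cdot\|_B\le e^{-\ell}\|\cdot\|_{B'}$. Markov's and Jensen's inequalities therefore give two facts that we use freely:
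\begin{equation}\label{eq:smooth}
\beta_{B'}(\{t:\|t\|_B>\tau\})\text{ is negligible},\qquad\mu*\beta_{B'}=e^{\pm\tau}\mu\ \text{ for $B$-smooth $\mu$ on $\Z$}.
\end{equation}

\subsection{Local densities}
Let $\nu_q(n)$ be the number of $z$ modulo $q$ with $P(z)\equiv n\pmod q$. Let $\chi_q$ be the part of its Fourier expansion with denominator exactly $q$. Both functions are real and multiplicative in $q$, and $\nu_q=\sum_{r\mid q}\chi_r$. Put $\sigma=1/(12d)$. The next two lemmas are proved in Appendix \ref{A:local}.

\begin{lemma}\label{lem:local}
There is $C=C(d)$ such that the following hold for all sufficiently large primes $p$.
\begin{enumerate}
\item $|\chi_p|\le d$, and $\E|\chi_{p^v}|\le2d\,p^{-\lceil v/(3d)\rceil}$ for $v\geq2$.
\item Every Fourier coefficient of $\chi_{p^v}$ has size at most $p^{-3\sigma v}$.
\item Let $n\geq1$ and $\psi(t)=\prod_{i\le n}\chi_p(z_i-t)$. Then $|\psi[\theta]|\le C^np^{-1/2}$ for $\theta\ne0$. As a function of $z_1,\dots,z_n$, the coefficient $\psi[0]$ has mean zero and mean square at most $C^n/p$.
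\end{enumerate}
\end{lemma}

Intersectivity is used only through the following statement.

\begin{lemma}\label{lem:padic}
There is $v_0=v_0(P)\in\N$ with the following property. For every squarefree $W$ and every $v\geq v_0$, there are a residue class $\CC\subseteq W^v\Z$ modulo $W^{v+v_0}$ and a function $\omega:\Z\to[0,1]$ of period $W^{O(v)}$ such that $\omega\nu_{W^i}=1_\CC$ for all sufficiently large $i$.
\end{lemma}

\section{The structure theorem}\label{S:structure}

The aim of this section is the following result. It is essential that $L_0$ does not depend on $T$.

\begin{theorem}\label{thm:structure}
Fix $\gamma>0$ and $j_0\in\N$, and let $\ell\le k_0\le\ell^{O(1)}$ be an integer. There is an integer $k_0\le L_0\le\ell^{O(1)}$ such that, for every choice of $T$, the following exist: a gauge $B$ with $\cx(B)\le L_0$, a $B$-smooth probability measure $\mu$ on $\Z^2$, nonnegative functions $X,Y,Z$ on $\Z$, and a nonnegative function $F$ supported on $A$. With
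$$f(x,y)=F(x,y)Z(x+y),\quad g(y,z)=F(z-y,y)X(z-y),\quad h(x,z)=F(x,z-x)Y(z-x),$$
they have these properties.
\begin{enumerate}
\item $X,Y,Z,g,h\le e^{L_0}$ and $f\le e^{O(\ell^2)}$.
\item $\int f(x,y)X(x)Y(y)\,d\mu\geq1-\gamma$.
\item Let $\mu_1,\mu_2$ be probability measures on $\Z$ that are smooth for a common $2\ell$-refinement of $B$. Then $|X\mu_1|,|Y\mu_1|,|Z\mu_1|\le1$. For $j\le j_0$ and $k\le k_0$, each of
$$t_{j,k}(h;X\mu_1,Z\mu_2),\quad t_{j,k}(g;Y\mu_1,Z\mu_2),\quad t_{1,k}(f;X\mu_1,Y\mu_2),\quad t_{1,k}(f^\top;Y\mu_1,X\mu_2)$$
is at most $1$, where $f^\top(y,x)=f(x,y)$.
\end{enumerate}
\end{theorem}

Within this section, $\eps\le10^{-3}$ is small in terms of $\gamma$, and $m$ is the least power of two exceeding $2^{j_0}\ell/\eps$. We put $K=k_0\ell^3$, $L=K\ell^3$, and $L_0=L^{85}$.

We need two lemmas. The first is of the same type as results in \cite{KM,JLLOS}, and it is proved in Appendix \ref{A:AP}.

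\begin{lemma}\label{lem:AP}
Fix $\eps'>0$, and let $\ell\le H\le\ell^{O(1)}$ be an integer. Suppose that $Y:\Z\to[0,e^H]$ satisfies $Y*\beta_{B'}\le1$ everywhere for all $H^{25}$-refinements $B'$ of $B$. Let $\pi_i\le e^H\mu_i$ for $i=1,2$, where all four are probability measures and $\mu_1,\mu_2$ are $B$-smooth. Then $\int Y\,d(\pi_1*\pi_2)\le1+\eps'$.
\end{lemma}

\begin{lemma}\label{lem:decomp}
Let $X:[N]\to[0,1]$, let $\mu$ be a $B$-smooth probability measure, and let $\delta\in[e^{-L},1]$ and $1\le r\le\ell^{O(1)}$. Then $X\mu$ is the sum of a measure of mass at most $2\delta$ and finitely many positive multiples of probability measures $X'\beta_{B'}(\cdot-x')$ of the following kind. The gauge $B'$ is an $O(rL)$-refinement of $B^+$, the function $X'$ maps $[N]$ to $[0,1/\delta]$, and $X'*\beta_{B''}\le1+\eps^2$ everywhere for all $r$-refinements $B''$ of $B'$.
\end{lemma}

\begin{proof}
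We may assume that $X$ vanishes off the support of $\mu$. Let $c$ be the least positive value of $\mu$ on $[N]$. If $|X\mu|>2\delta$, then $\max X*\beta_{B^+}\geq\delta$ by \eqref{eq:smooth}. Starting from $B^+$, pass to an $r$-refinement whenever this increases the maximum by a factor $1+\eps^2$. After $O(L)$ steps we stop at a gauge $B'$, with maximum $\delta'\geq\delta$ attained at $x'$. Then $X'=X/\delta'$ is as required. Subtract $cX\beta_{B'}(\cdot-x')\le X\mu$ from $X\mu$ and repeat with the remainder. Each round removes mass at least $c\delta$, so the process ends.
\end{proof}

\subsection{The weights $X$ and $Y$}
For a measure $\pi$ on $\Z^2$, let $b_\pi(z)$ be the mass of the line $x+y=z$, and let $a_\pi(z)$ be the mass of the part of that line in $A$. Define
$$\Phi(\pi)=\sum_{z:\,b_\pi(z)>0}\frac{a_\pi(z)^m}{b_\pi(z)^{m-1}}.$$
The function $a^m/b^{m-1}$ is convex and homogeneous of degree one. Hence $\Phi$ is homogeneous and countably subadditive, and $\Phi(\pi)\le|\pi|$. It is also $2m$-Lipschitz for the $\ell^1$-norm, and $\pi'=e^{\pm2\tau}\pi$ implies $\Phi(\pi')=(1+o(1))\Phi(\pi)$.

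Let $\Phi_i$ be the supremum of $\Phi(\pi)/|\pi|$ over the products
$$\pi=X\beta_B(\cdot-x_0)\otimes Y\beta_B(\cdot-y_0)$$
in which $X,Y:[N]\to[0,1]$, $\cx(B)\le iL^{84}$, and both factors have mass at least $e^{-iK}$. Taking $B=(\emptyset,1,N,1,0)$, $x_0=y_0=0$, and $X=Y=1_{[N]}$, we get $\Phi_1\geq e^{-m\ell}$ from Jensen's inequality. Since $\Phi_i\le1$, there is $i=O(\ell^2)$ with $\Phi_{i+2}\le2\Phi_i$. Write $\Phi_i=\rho^m$, so that $e^{-\ell}\le\rho\le1$.

Take a product $\pi$ as above with $\Phi(\pi)\geq\frac34\rho^m|\pi|$. Apply Lemma \ref{lem:decomp} to its first factor, with $\delta=e^{-(i+1)K}$ and $r=L^{82}$. For each resulting piece, with gauge $B_1$, regard $\beta_B(\cdot-y_0)$ as $B_1$-smooth and apply the lemma to the second factor, with the same $\delta$ and $r=L^{80}$. The discarded mass is at most $4e^{-K}|\pi|$. By subadditivity, we obtain new functions $X,Y:[N]\to[0,e^{(i+1)K}]$ and translates $\beta_1=\beta_{B_1}(\cdot-x_1)$ and $\beta_2=\beta_{B_2}(\cdot-y_2)$ such that
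\begin{equation}\label{eq:large}
|X\beta_1|=|Y\beta_2|=1,\qquad\Phi(X\beta_1\otimes Y\beta_2)\geq\rho^m/2.
\end{equation}
Here $X,Y\le e^L$, the gauge $B_2$ is an $O(L^{81})$-refinement of $B_1^+$, and $\cx(B_2)\le(i+1)L^{84}$. Moreover,
\begin{equation}\label{eq:spread}
X*\beta_{B'},\ Y*\beta_{B'}\le1+\eps^2\quad\text{for all $L^{80}$-refinements $B'$ of $B_2$}.
\end{equation}

We record three consequences. Let $\mu_1,\mu_2$ on $\Z$ and $\mu$ on $\Z^2$ be probability measures that are smooth for a common $\ell^4$-refinement $B'$ of $B_2$. This condition will hold in every application below. First, \eqref{eq:smooth} and \eqref{eq:spread} give $|X\mu_1|,|Y\mu_1|\le1+\eps$. Second, for $0\le U,V\le1$,
\begin{equation}\label{eq:rect}
\iint Y(z\pm x)U(x)V(z)\,d\mu_1(x)\,d\mu_2(z)\le(1+\eps)|U\mu_1||V\mu_2|+e^{-L^3},
\end{equation}
and likewise for $X$. This is trivial if $|U\mu_1|$ or $|V\mu_2|$ is below $e^{-2L^3}$. Otherwise it follows from Lemma \ref{lem:AP} with $H=2L^3$. Third, for $0\le X'\le X$ and $0\le Y'\le Y$,
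\begin{equation}\label{eq:extremal}
\Phi\big((X'\otimes Y')\mu\big)\le3\rho^m\big|(X'\otimes Y')\mu\big|+3e^{-K}.
\end{equation}
To see this, use \eqref{eq:smooth} to replace $\mu$ by an average of translates of $\beta_{B'^+}\otimes\beta_{B'^+}$. Each translate gives a product $\pi'$ whose factors have mass at most $2$. If both have mass at least $e^{-K}$, then $\Phi(\pi')\le\Phi_{i+2}|\pi'|\le2\rho^m|\pi'|$. If not, then $\Phi(\pi')\le2e^{-K}$.

\subsection{The weight $Z$}
Put
$$a(z)=\int1_A(z-y,y)X(z-y)Y(y)\,d\beta_2(y),\qquad b(z)=\int X(z-y)Y(y)\,d\beta_2(y).$$
Let $z=z_0+t$, where $z_0$ and $t$ are independent with laws $\beta_1(\cdot-y_2)$ and $\beta_{B_2^+}$. By \eqref{eq:smooth}, we may replace $\beta_1(x)$ by $\beta_1(x+y-y_2)$ in \eqref{eq:large} and then introduce the shift $t$. This gives
$$\E\,a(z)^m/b(z)^{m-1}\geq\rho^m/3.$$
We show that most of this comes from points where $b(z)$ is close to $1$.

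For each fixed $z_0$, the expectation over $t$ is at most $7\rho^m$, by \eqref{eq:extremal} and \eqref{eq:rect}. The quantity $\int X(z_0-y)\,d\beta_2(y)$ is at most $1+\eps^2$ and has mean at least $e^{-\tau}$. It is therefore at least $1-\eps$ except with probability $2\eps$, and the exceptional $z_0$ contribute at most $14\eps\rho^m$. Next, if $\|t\|_{B_2}\le\tau$, then
$$\int Y(y+t)\,d\beta_2(y)\geq e^{-\tau},\qquad b(z_0+t)\geq e^{-\tau}\int X(z_0-y)Y(y+t)\,d\beta_2(y).$$
Removing one factor at a time with \eqref{eq:rect}, we see that both kernels $X(z_0-y)$ and $Y(y+t)$ have $t_{2,K}\le(1+2\eps)^{2K}$. Divide them by $1+2\eps$ and apply Lemma \ref{lem:lower} with $3\eps$ in place of $\gamma$. The probability that $z_0$ is not exceptional and $b(z)<1-31\eps$ is then $e^{-\Omega(K)}$. By \eqref{eq:rect}, the probability that $b(z)>2$ is at most $e^{-L^2}$, and any event of probability $p$ contributes at most $2p+e^{-L^2}$ to $\E b(z)$. Since $a\le b$, we conclude that $\E\,a^m1_{a\le2}\geq\frac14(1-31\eps)^m\rho^m$. Hence
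$$Z_0=(a/\rho)^m\,1_{\rho/2\le a\le2}$$
has expectation at least $(1-32\eps)^m$.

We have $Z_0\le e^{2m\ell}$. The iteration in Lemma \ref{lem:decomp} therefore gives an $O(\ell^3)$-refinement $B_3$ of $B_2^+$ and a point $z_3$ such that $\delta_3=Z_0*\beta_{B_3}(z_3)\geq(1-32\eps)^m$, and $Z_0*\beta_{B'}\le(1+\eps^2)\delta_3$ for all $6\ell$-refinements $B'$ of $B_3$. Define
$$B=B_3^+,\qquad Z=Z_0/\delta_3,\qquad\mu(x,y)=\beta_{B_3}(x+y-z_3)\beta_2(y).$$
Let $F(x,y)=1_A(x,y)/a(x+y)$ if $Z(x+y)>0$, and let $F(x,y)=0$ otherwise. Then $F\le2e^\ell$, property (1) holds, and the integral in (2) equals $1$. For $\mu_1$ as in (3) we have $|Z\mu_1|\le1+\eps$.

\subsection{Relative sifting}
Let $\mu_1,\mu_2$ be as in (3). Put $\xi=X\mu_1$, $\zeta=Z\mu_2$, and $\vartheta=1+40\eps$. We claim that, for $0\le U,V\le1$,
\begin{align}
\iint hUV\,d\xi\,d\zeta&\le e^{2\ell}|U\xi||V\zeta|+e^{-L^3/2},\label{eq:coarse}\\
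\Big\|\int h(x,\cdot)U(x)\,d\xi(x)\Big\|_{L^m(\zeta)}&\le\vartheta\big(|U\xi|+e^{-K/2}\big).\label{eq:fine}
\end{align}
The first bound follows from \eqref{eq:rect}. For the second, put $\delta=|U\xi|+e^{-K/2}$ and $b_U(z)=\int Y(z-x)U(x)\,d\xi(x)$. Define $a_U(z)$ by inserting the factor $1_A(x,z-x)$. By \eqref{eq:rect}, we have $\int b_U\,d\mu_2\le2\delta$, and $b_U\le(1+2\eps)\delta$ off a set of $\mu_2$-measure $e^{-L^3/2}$. Applying \eqref{eq:extremal} to the measure $\mu_1(x)\mu_2(x+y)$ gives
$$\int a_U^m\,d\mu_2\le((1+2\eps)\delta)^{m-1}(6\rho^m\delta+3e^{-K})+(2e^L)^me^{-L^3/2}\le((1+3\eps)\rho\delta)^m.$$
The function in \eqref{eq:fine} is $a_U/a$ on the support of $Z$, and $Z\le(a/\rho)^m(1-32\eps)^{-m}$. This proves \eqref{eq:fine}.

We now show that $t_{j,k}(h;\xi,\zeta)\le\vartheta^{8jk}$ for $j\le j_0$ and $k\le k_0$. As in \cite{JLLOS}, the idea is to use H\"older's inequality so that the factor $e^{2\ell}$ in \eqref{eq:coarse} appears only to a small power. Repeated use of \eqref{eq:coarse} gives
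\begin{equation}\label{eq:crude}
t_{j,k}(h;\xi,\zeta)\le e^{3\ell jk}|\xi|^j+e^{-L^2}\qquad(k\le2k_0),
\end{equation}
so we may assume that $|\xi|\geq e^{-K/8}$.

Let $G:\Z^j\to[e^{-K/4},1]$ be arbitrary, and let $\bx=(x_1,\dots,x_j)$ have the law $\mathbf P$ proportional to $G\xi^j$. For fixed $z$, define
$$\phi_i=\E\Big[\prod_{i'\le i}h(x_{i'},z)\,\Big|\,x_{i+1},\dots,x_j\Big],\qquad\psi_i=\E\big[h(x_i,z)\,\big|\,x_{i+1},\dots,x_j\big].$$
Norms and integrals of these functions are taken with respect to $\mathbf P\otimes\zeta$. The conditional law of $x_i$ is proportional to $U\xi$ for some $U$ with values in $[e^{-K/4},1]$. Thus \eqref{eq:fine} gives $\|\psi_i\|_m\le\vartheta^2$. Let $n=m/2^{i-1}$. The conditional H\"older inequality gives $\phi_i^n\le\psi_i^{n-1}\E[h(x_i,z)\phi_{i-1}^n\mid x_{i+1},\dots,x_j]$. Hence
$$\Big(\int\phi_i^{n/2}\Big)^2\le\int\psi_i^{n-1}\cdot\int h(x_i,z)\phi_{i-1}^n\le2\vartheta^{2n}\Big(e^{2\ell}\int\phi_{i-1}^n+1\Big).$$
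For the last step, expand the $n$-th power. This writes $\phi_{i-1}^n$, multiplied by the density of $(x_i,\dots,x_j)$, as an integral of nonnegative products $U(x_i)V(z)$ of total size $e^{O(mL)}$. Then apply \eqref{eq:coarse} to each product. Since $n\geq2\ell/\eps$, induction gives $\|\phi_i\|_{m/2^i}\le\vartheta^{3i+1}$.

Put $H(\bx)=\int\prod_{i\le j}h(x_i,z)\,d\zeta(z)$. We have shown that $\int H\,d\mathbf P=\int\phi_j\le\vartheta^{3j+2}$. Take $G=1$ on $E=\{H>\vartheta^{3j+3}\}$ and $G=e^{-K/4}$ elsewhere. Then $\mathbf P(E)\le1/\vartheta$, so $\xi^j(E)\ll e^{-K/4}$. By \eqref{eq:crude},
$$t_{j,k}(h;\xi,\zeta)=\int H^k\,d\xi^j\le\vartheta^{j+(3j+3)k}+\xi^j(E)^{1/2}\,t_{j,2k}(h;\xi,\zeta)^{1/2}\le\vartheta^{8jk}.$$
The same proof applies to $g$, since \eqref{eq:rect} and \eqref{eq:extremal} are symmetric in $X$ and $Y$.

For $f$, observe that $\int f(x,y)Y(y)\,d\mu_2(y)=\sum_zh(x,z)Z(z)\mu_2(z-x)$. Let $\mu_1,\mu_2$ be $B'$-smooth. By \eqref{eq:smooth}, up to a negligible error,
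$$t_{1,k}(f;X\mu_1,Y\mu_2)\le e^{(k+1)\tau}\sup_{x_0}t_{1,k}\big(h;X\beta_{B'^+}(\cdot-x_0),Z\mu_2(\cdot-x_0)\big).$$
The argument above applies to the right-hand side, because it needs only that the first measure be smooth for an $O(\ell)$-refinement of $B$. Hence $t_{1,k}(f;X\mu_1,Y\mu_2)\le\vartheta^{9k}$, and similarly for $f^\top$. Dividing $X,Y,Z$ by $1+\eps$ and $F$ by $\vartheta^9$ completes the proof of Theorem \ref{thm:structure}. \qed

\section{Counting with the model}\label{S:model}

From now on, $c_0=\sigma^2/3$ and $\kappa=c_0/10$. We let $j_0$ and $C_1$ be integers that are sufficiently large in terms of $d$, and we put $\eps=1/j_0$. We call integer parameters $u,k_0,L,w,W$ \emph{suitable} if
$$u\geq\ell,\qquad k_0=u^{C_1}\le L,\qquad L^{3/\eps}\le w\le\ell^{O(1)},$$
and every prime $p\le w$ divides $W$. Fix suitable parameters. Let $\CQ$ be the set of positive integers coprime to $W$, and let $\CQ_R=\CQ\cap[1,R]$.

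A \emph{class} means a residue class $\ca$ with modulus $q\in\CQ$, where $q=1$ is allowed. For a measure $\pi$ we write $\pi_\ca=q1_\ca\pi$. A probability measure $\mathfrak m$ is \emph{flat} if $|\mathfrak m(\ca)-1/q|\le N^{-1/2}$ for every class. If a function has moderate size and a moderate period in $\CQ$, then its integral against a flat measure differs negligibly from its mean.

\begin{definition}
A system $(\xi,\eta,\zeta,g,h)$ of three measures on $\Z$ and two functions $g,h:\Z^2\to[0,e^L]$ is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] Each of $\xi,\eta,\zeta$ is at most $e^L$ times a flat measure.
\item[(R2)] For all classes $\ca,\cc$ with moduli at most $e^w$, and all $j\le j_0$ and $k\le k_0$, the quantities $|\xi_\ca|$, $|\eta_\ca|$, $|\zeta_\cc|$, $t_{j,k}(h;\xi_\ca,\zeta_\cc)$, and $t_{j,k}(g;\eta_\ca,\zeta_\cc)$ are at most $1$.
\end{itemize}
For coprime $s,q\in\CQ$ we then define
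$$K_q^s(x,y)=\int h(x,z)g(y,z)\,(\nu_s\chi_q)(z-x-y)\,d\zeta(z),\qquad K_q=K_q^1.$$
Norms and measures in $(x,y)$ refer to $\xi\otimes\eta$ unless we say otherwise.
\end{definition}

The main result of this section reduces the model to one small modulus, which depends on the point.

\begin{theorem}\label{thm:core}
Every regular system has the following properties.
\begin{enumerate}
\item If $R\geq w$ and $\CI$ is a set of moderate elements of $\CQ$ exceeding $R$, then $\|\sum_{q\in\CI}\pm K_q\|_2\ll R^{-c_0/4}$ for all choices of signs.
\item Let $\CJ\supseteq\CQ_{\exp(2u^2)}$ be a set of moderate elements of $\CQ$. For each $(x,y)$ outside a set of measure $e^{-u}$, there is $s\in\CQ$ with $\log s\le k_0^{1/2}$ such that
$$\sum_{q\in\CJ}K_q(x,y)=K_1^s(x,y)+o(1).$$
\end{enumerate}
\end{theorem}

We deduce this from the following estimate.

\begin{proposition}[Moment estimate]\label{prop:moment}
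Consider a regular system. Let $s\in\CQ_{e^L}$ and $k\le k_0/(2j_0)$, let $R\geq w$ be moderate, and let $V\geq1$. Let $a(\bq)\in[-1,1]$ be supported on tuples $\bq\in\CQ_R^k$ with entries coprime to $s$ and with $\lcm(\bq)\geq V$. Then
$$\Big\|\sum_\bq a(\bq)K_{q_1}^s\cdots K_{q_k}^s\Big\|_2^2\le R^{O(\eps)k}V^{-c_0}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:core} assuming Proposition \ref{prop:moment}]
For (1), apply the proposition with $k=1$ on each of the ranges $(R,R^2]$, $(R^2,R^4]$, and so on.

For (2), choose $i_0=O(\log u)$ so that $R_0=w^{2^{i_0}}$ lies in $[e^{u^2},e^{2u^2}]$. For $0\le i\le i_0$, put
$$R_i=R_0^{2^{-i}},\qquad U_i=R_0^{(10/c_0)^i},\qquad Q=R_0U_{i_0}^{2u^2}.$$
Then $\log Q\le k_0^{1/2}$ if $C_1$ is large enough. For a set $S$ of primes in $\CQ$, put $s(S)=\prod_{p\in S}p^{2u^2}$ and $\Pi(S)=\prod_{p\in S}(1-p^{-\kappa})^{-1}$. If the product of the primes in $S$ is at most $U_{i_0}$, then $|S|\le w^\eps$, and so $\Pi(S)\le2$.

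\step{Step 1: Finding the core.}
We claim that for each $(x,y)$ outside a set of measure $O(R_0^{-\kappa})$, and each $i\le i_0$, there is a set $S$ with product at most $U_i$ such that $s=s(S)$ satisfies
\begin{equation}\label{eq:inv}
|K_q^s(x,y)|\le\Pi(S)q^{-\kappa}\quad\text{for all $q\in\CQ$ coprime to $s$ with }R_i<q\le Q/s.
\end{equation}
Part (1) with random signs, used on the ranges $(R,R^2]$, gives $\sum_{R_0<q\le Q}q^{2\kappa}\|K_q\|_2^2\ll R_0^{-\kappa}$. So for $i=0$ we may take $S=\emptyset$.

Now let $i<i_0$, and let $k$ be the least integer with $R_i^{c_0k/4}\geq U_i^2$. Then $U_iR_i^k\le U_{i+1}$, and in particular $k\le k_0^{1/2}$. Given $s$, call $q\in\CQ_{R_i}$ \emph{heavy} if it is coprime to $s$ and $|K_q^s(x,y)|>R_i^{-\kappa}$. Apply Proposition \ref{prop:moment} with random signs, followed by Markov's inequality. The set of $(x,y)$ having $k$ heavy moduli with least common multiple at least $R_i^{k/2}$ has measure at most
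$$R_i^{(2\kappa+O(\eps)-c_0/2)k}\le U_i^{-2}.$$
We discard this set for each of the at most $U_i$ possible sets $S$.

At a remaining point, take $S$ satisfying \eqref{eq:inv}. Choose heavy moduli $q_1,q_2,\dots$ for as long as possible, subject to the condition that the part of each one coprime to its predecessors exceeds $R_{i+1}=R_i^{1/2}$. Fewer than $k$ are chosen. Adjoin their prime factors to $S$. The resulting set $S'$ has product at most $U_{i+1}$. Let $s'=s(S')$, and let $q\in\CQ$ be coprime to $s'$ with $R_{i+1}<q\le Q/s'$. Then
$$K_q^{s'}=\sum_{r\mid s'/s}K_{rq}^s.$$
If $rq>R_i$, then \eqref{eq:inv} applies to $K^s_{rq}$. If $rq\le R_i$, then $rq$ is not heavy, since otherwise the selection could have continued. In both cases $|K_{rq}^s|\le\Pi(S)(rq)^{-\kappa}$. Summing over $r$ gives \eqref{eq:inv} for $S'$ and $i+1$.

\step{Step 2: Sums of small terms.}
Fix $s\in\CQ_Q$, a number $w\le R\le Q$, and a set $\CI\subseteq\CQ\cap(R,R^2]$ of integers coprime to $s$. Let $k=\lfloor k_0/(2j_0)\rfloor$. We claim that the set of $(x,y)$ where
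\begin{equation}\label{eq:light}
\max_{q\in\CI}|K_q^s|\le2R^{-\kappa}\qquad\text{and}\qquad\Big|\sum_{q\in\CI}K_q^s\Big|>R^{-\kappa^2}
\end{equation}
has measure at most $2^{-k}$. Expand the $k$-th power of the sum. By the count of patterns at the start of Section \ref{S:moment}, at most $R^{(\kappa/2+O(\eps))k}$ tuples have least common multiple below $R^{\kappa k/2}$. Under \eqref{eq:light}, these tuples contribute at most $R^{-\kappa k/3}$. The other tuples then contribute at least $\frac12R^{-\kappa^2k}$ in absolute value. By Proposition \ref{prop:moment}, their contribution has squared $L^2$-norm at most $R^{(O(\eps)-5\kappa^2)k}$. The claim follows from Markov's inequality.

\step{Step 3: Conclusion.}
Take $s$ from Step 1 with $i=i_0$. Since $R_{i_0}=w$, we have $|K_q^s|\le2q^{-\kappa}$ for all $q\in\CQ_{R_0}\setminus\{1\}$ coprime to $s$. No prime divides an element of $\CQ_{R_0}$ more than $2u^2$ times. Hence
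$$K_1^s+\sum_{\substack{q\in\CQ_{R_0}\setminus\{1\}\\(q,s)=1}}K_q^s=\sum_{q\in\CQ_{R_0}}K_q+\sum_{q\in\CI_s}K_q$$
for a set $\CI_s\subseteq(R_0,Q]$ that depends only on $s$. On $\CI_s$ we have $|K_q|\le q^{-\kappa}$, by the case $i=0$. Split the first and last sums into ranges $(R,R^2]$ with $R=w,w^2,w^4,\dots$. Apply Step 2 to each range, with a union bound over all possible $s$. Outside a further set of measure $O(Q^22^{-k})$, both sums are $O(w^{-\kappa^2})$. Finally, (1) shows that the sum of $K_q$ over $\CJ\setminus\CQ_{R_0}$ is $o(1)$ outside a set of measure $R_0^{-\kappa}$. The exceptional sets have total measure less than $e^{-u}$.
\end{proof}

\subsection{A lower bound}
We also need an arithmetic level-$d$ inequality, which is proved in Section \ref{S:moment}. It is a variant of the inequality of Green and Sawhney \cite{GS}, which rests on work of Keller, Lifshitz, and Marcus \cite{KLiM}. Our version has weaker constants, but it involves only moduli up to $R$. For a measure $\pi$, let $\Gamma_R(\pi)=1+\max|\pi_\ca|$, where the maximum is over the classes with modulus at most $R$.

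\begin{lemma}\label{lem:level}
Let $R\geq w$ be moderate, and let $\pi$ be at most $e^{L^3}$ times a flat measure. For every class $\ca$ with modulus $r\le R$,
$$\sum_{\substack{q\in\CQ_{R/r}\\(q,r)=1}}\ \sum_{\den\theta=q}|\widehat{\pi_\ca}(\theta)|^2\le R^{O(\eps)}\Gamma_R(\pi)^2.$$
\end{lemma}

\begin{proposition}\label{prop:model}
Consider a regular system with $u=\ell^3$, and let $\CJ$ be as in Theorem \ref{thm:core}. Let $0\le f\le e^{O(\ell^2)}$ satisfy $t_{1,k_0}(f;\xi,\eta_\ca)\le1$ and $t_{1,k_0}(f^\top;\eta,\xi_\ca)\le1$ for all classes of modulus at most $e^w$. Suppose that each of $\iint f\,d\xi\,d\eta$, $\iint g\,d\eta\,d\zeta$, and $\iint h\,d\xi\,d\zeta$ is at least $1-10^{-10}$. Then there is a set $G\subseteq\Z^2$ with
$$\iint_Gf\sum_{q\in\CJ}K_q\,d\xi\,d\eta\geq\frac12.$$
\end{proposition}

\begin{proof}
Put $\gamma=1/100$ and $Q=\exp(k_0^{1/2})$. We call $f\cdot(\xi\otimes\eta)$ the \emph{$f$-measure}. A set of measure $O(e^{-u})$ has $f$-measure $o(1)$. Write $\bar h(x,\cc)=\int h(x,\cdot)\,d\zeta_\cc$ and $\bar h(x)=\bar h(x,\Z)$. We discard the following sets of pairs, together with the analogous sets for $g$.

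First, discard the pairs for which $\bar h(x,\cc)$ or $\int f(x,\cdot)\,d\eta_\cc$ exceeds $1+\gamma^2$ for some class $\cc$ of modulus at most $Q$. Their measure is at most $2Q^2(1+\gamma^2)^{-k_0}\le e^{-u}$.

Second, discard those with $\bar h(x)<1-\gamma^2$. By (R2) we have $\int(\bar h-1)^2\,d\xi\le2\gamma^5$. These $x$ therefore have $\xi$-measure at most $2\gamma$, and we lose $f$-measure at most $4\gamma$.

Third, put $J_q(x,t)=\int h(x,z)\chi_q(z-t)\,d\zeta(z)$, and let $q$ range over $\CQ_Q\setminus\{1\}$. For each remaining $x$,
$$\int f(x,y)\sum_qq^{2\sigma}J_q(x,x+y)^2\,d\eta(y)\le2\sum_qq^{2\sigma}\E_tJ_q(x,t)^2=o(1).$$
The last step uses Parseval's identity, Lemma \ref{lem:local}(2), and Lemma \ref{lem:level} for the measure $h(x,\cdot)\zeta$. These show that the range $R<q\le R^2$ contributes at most $R^{O(\eps)-4\sigma}$. After losing $f$-measure $o(1)$, we may thus assume that $|J_q(x,x+y)|\le q^{-\sigma}$ for all these $q$.

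Finally, discard the exceptional set of Theorem \ref{thm:core}(2). Discard also the exceptional set of Lemma \ref{lem:lower}, with $k=k_0$, for each measure $\zeta_\cc$ with $\cc$ of modulus at most $Q$. The set $G$ of remaining pairs has $f$-measure at least $1-9\gamma$.

Let $(x,y)\in G$, with modulus $s\le Q$ from Theorem \ref{thm:core}. Choose a class $\cc$ modulo $s$ with probability $\nu_s(\cc-x-y)/s$. Since $s$ has at most $w^\eps$ prime factors, all larger than $w$,
$$\E_\cc\bar h(x,\cc)=\sum_{q\mid s}J_q(x,x+y)\geq1-\gamma^2-o(1).$$
We also have $\bar h(x,\cc)\le1+\gamma^2$. So $\bar h(x,\cc)\geq1-\gamma$ with probability at least $1-3\gamma$, and the same holds for $g$. Lemma \ref{lem:lower} now gives
$$K_1^s(x,y)=\E_\cc\int h(x,\cdot)g(y,\cdot)\,d\zeta_\cc\geq(1-6\gamma)(1-10\gamma).$$
The proposition follows on integrating over $G$.
\end{proof}

\section{The moment estimate}\label{S:moment}

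Given a moderate $R\geq w$, put $D=\log R/\log w$. An element of $\CQ_R$ has at most $D$ prime factors, counted with multiplicity, and $L^{3D}\le R^\eps$.

Let $p_1<\dots<p_n$ be the primes dividing a tuple $\bq\in\CQ_R^k$, and write $q_i=\prod_lp_l^{v_{l,i}}$. We call the matrix $(v_{l,i})$ the \emph{pattern} of $\bq$. A tuple is determined by its pattern and by $\rad(q_1\cdots q_k)=p_1\cdots p_n$. There are at most $(4k)^{kD}$ patterns. Indeed, we may list all the prime factors in increasing order, and record for each one its index $i$ and whether it equals its predecessor. For $k\ll L^3$, this count is $R^{O(\eps)k}$.

\subsection{Moments in one variable}
We begin with an inequality of Rosenthal type. For $q\in\CQ_R$, let $\phi_q$ be a linear combination of characters with denominator exactly $q$. For $\lambda\geq0$, define
$$\|\phi\|_{(\lambda)}^2=\max_{r\in\CQ_R}\ \max_{\ca\bmod r}\ \sum_{\substack{q\in\CQ_{R/r}\\(q,r)=1}}q^\lambda\E_{t\in\ca}|\phi_{rq}(t)|^2.$$

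\begin{lemma}\label{lem:rosenthal}
We have
$$\sum_{\bq\in\CQ_R^k}\rad(q_1\cdots q_k)^\lambda\,\big|\E\phi_{q_1}\cdots\phi_{q_k}\big|\le(4k)^{kD}\|\phi\|_{(\lambda)}^k.$$
\end{lemma}

\begin{proof}
Fix a pattern. The mean vanishes unless each prime divides at least two of the $q_i$, so assume that this holds. For each $l$, introduce a variable $(p_l,t_l)$, where $t_l$ is a $p_l$-adic integer. Give it the measure that is $p^\lambda$ times Haar measure on each fibre $\{p\}\times\Z_p$. Let $\Phi_i$ be $|\phi_{q_i}|$, viewed as a function of the variables with $v_{l,i}>0$. We set it to zero unless those primes are increasing and $q_i\in\CQ_R$. The pattern contributes at most $\int\prod_i\Phi_i$.

Let $\Phi_i'$ be the $L^2$-norm of $\Phi_i$ in the variables whose first occurrence is at index $i$. With the convention $0/0=0$,
$$\Big(\int\prod_i\Phi_i\Big)^2\le\int\prod_i(\Phi_i/\Phi_i')^2\cdot\int\prod_i\Phi_i'^2.$$
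In the first integral on the right, integrate for $i=k,k-1,\dots,1$ over the variables that first occur at $i$. Each step gives at most $1$. In the second, integrate in the same order over the variables whose second occurrence is at $i$. At that stage they appear only in $\Phi_i'$, and the step gives at most $\|\phi\|_{(\lambda)}^2$. Now sum over patterns.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:level}]
Choose $\ca$ and $r$ to maximize the left-hand side, and call the maximum $E^2$. For $q$ in the range of summation, put $\phi_q(t)=\int c_q(t-z)\,d\pi_\ca(z)$, where $c_q$ is the Ramanujan sum. Put $\phi_q=0$ for other $q$. Let $k$ be an even integer in $[L^3,L^3+2]$. By H\"older's inequality, flatness, and Lemma \ref{lem:rosenthal},
$$E^2=\int\sum_q\phi_q\,d\pi_\ca\ll\Gamma_R(\pi)\Big(1+\E\Big(\sum_q\phi_q\Big)^k\Big)^{1/k}\ll\Gamma_R(\pi)\big(1+(4k)^D\|\phi\|_{(0)}\big).$$
The function $c_{r'}(t-z)$ is a signed sum of at most $2^D$ terms $r''1_{z\equiv t\ (r'')}$ with $r''\mid r'$. So on a fixed class modulo $r'$, the function $\phi_{r'q}$ is a signed sum of at most $2^D$ functions $\int c_q(t-z)\,d\pi_\cb(z)$. Here the classes $\cb$ have moduli $rr''$ and do not depend on $q$. By the maximality of $E$, we get $\|\phi\|_{(0)}\le2^DE$. Hence $E\ll(8k)^D\Gamma_R(\pi)$.
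\end{proof}

\subsection{Fourier coefficients of products of local densities}

\begin{lemma}\label{lem:kernel}
Let $k\le L$. Let $\zeta$ be at most $e^{2L}$ times a flat measure, and suppose that $|\zeta_\cc|\le R^{3\eps}$ for all classes of modulus at most $R$. For coefficients $|a(\bq)|\le1$, put
$$\Psi_\bz(t)=\sum_{\bq\in\CQ_R^k}a(\bq)\prod_{i\le k}\chi_{q_i}(z_i-t),\qquad\Sigma(\bz)=\max_\theta\,(\den\theta)^\sigma|\Psi_\bz[\theta]|.$$
Then $\int\Sigma\,d\zeta^k\le R^{O(\eps)k}$.
\end{lemma}

\begin{proof}
At a cost of $R^{O(\eps)k}$, we may make three reductions. We fix the pattern of $\bq$. We fix the set $\mathcal N$ of indices $l$ for which $p_l\mid\den\theta$, so that $\theta$ determines these primes. We also divide each $\chi_{p^v}$ with $v\geq1$ by a large constant, so that the constants in Lemma \ref{lem:local}(1),(3) become $1$.

The product in $\Psi_\bz$ equals $\prod_l\psi_l(t)$, where $\psi_l(t)=\prod_i\chi_{p_l^{v_{l,i}}}(z_i-t)$. Its coefficient at $\theta=\sum_l\theta_l$ is $\prod_l\psi_l[\theta_l]$, where $\den\theta_l$ divides $p_l^{v_l}$ and $v_l=\max_iv_{l,i}$. If $v_l\geq2$, then
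$$|\psi_l[\theta_l]|\le m_l(\bz):=\E_t\prod_{i:\,v_{l,i}\geq2}\big|\chi_{p_l^{v_{l,i}}}(z_i-t)\big|.$$
When this product has one factor, $m_l\le p_l^{-\lceil v_l/(3d)\rceil}$ pointwise. When it has more, $\E_\bz m_l\le p_l^{-1-v_l/(3d)}$. We divide the indices into three types.
\begin{enumerate}
\item The indices $l\in\mathcal N$ with at most one exponent $v_{l,i}\geq2$. For these, $(\den\theta_l)^\sigma|\psi_l[\theta_l]|\le1$, by the pointwise bound or by Lemma \ref{lem:local}(3).
\item The other indices with $v_l\geq2$. For these, $(\den\theta_l)^\sigma|\psi_l[\theta_l]|\le b_l(\bz)$, where $b_l=p_l^{\sigma v_l}m_l$ if $l\in\mathcal N$ and $b_l=m_l$ otherwise. In both cases $\E b_l\le1/p_l$.
\item The indices $l\notin\mathcal N$ with $v_l=1$. For these, $\psi_l[0]$ is $1$-bounded, with mean zero and mean square at most $1/p_l$.
\end{enumerate}
Let $E(\bz)$ be the sum of $\prod b_l(\bz)$ over all choices of the primes of type (2) that extend to a tuple in $\CQ_R^k$. For each of the at most $R^k$ choices of the primes of types (1) and (2), let $G(\bz)$ be the sum of $a(\bq)\prod\psi_l[0]$ over the primes of type (3). In these definitions, each product runs over the indices of the type being summed. Then $\Sigma\le E\max_G|G|$.

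Each term of $E$ is nonnegative and has a period in $\CQ_R$ in each variable $z_i$. Also $\sum_{p\le R}1/p\le L$, since $R$ is moderate. Therefore
$$\int E\,d\zeta^k\le R^{3\eps k}L^{kD},\qquad\text{and trivially}\qquad E\le R^{O(k)}.$$
Now expand $\E G^{2L}$ as a sum over $2L$-tuples of squarefree numbers, each with at most $kD$ prime factors. (If $a$ is complex, treat its real and imaginary parts separately.) A term vanishes if some prime occurs only once. Otherwise each distinct prime $p$ contributes a factor at most $1/p$. Counting patterns gives $\E G^{2L}\le(8L^2)^{2LkD}$. By flatness,
$$\big\|\max_G|G|\big\|_{L^{2L}(\zeta^k)}\ll(R^ke^{2kL})^{1/(2L)}(8L^2)^{kD}\le R^{O(\eps)k}.$$
The two bounds for $E$ show that its norm in the dual exponent $2L/(2L-1)$ is at most $R^{O(\eps)k}$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:moment}}
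The idea is to replace $x+y$ inside the functions $\chi_q$ by an independent variable $t$.

\step{Step 1: Removing $s$.}
The measure $\xi\otimes\eta$ is the average of $\xi_\ca\otimes\eta_\cb$ over classes $\ca,\cb$ modulo $s$. Fix these classes. Then $K_q^s$ is the function $K_q$ for the measures $\xi_\ca$, $\eta_\cb$, and $\nu_s(\cdot-\ca-\cb)\zeta$. The last measure is a convex combination of the measures $\zeta_\cc$, and $t_{j,k}^{1/k}$ is convex in its last argument by Minkowski's inequality. So we may assume that $s=1$, provided that we replace $W$ by $Ws$, $e^L$ by $e^{2L}$ in (R1), and $e^w$ by $e^{w/2}$ in (R2).

Expand the square and rename $2k$ as $k$, so that now $j_0k\le k_0$. Put $\pi^{x,y}=h(x,\cdot)g(y,\cdot)\zeta$. We have to bound $\iint\mathcal K_{x,y}(x+y)\,d\xi\,d\eta$, where
$$\mathcal K_{x,y}(t)=\int\Psi_\bz(t)\,d(\pi^{x,y})^k(\bz).$$
Here $\Psi$ is as in Lemma \ref{lem:kernel}, with coefficients supported on $\lcm(\bq)\geq V$. The function $\mathcal K_{x,y}$ is a square, so it is nonnegative for \emph{every} $t$.

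For all classes with moduli at most $R^k$, and all $j\le j_0$ and $k'\le k_0$, we have
\begin{equation}\label{eq:weak}
|\xi_\ca|,|\eta_\ca|,|\zeta_\cc|\le R^{3\eps},\qquad t_{j,k'}(h;\xi_\ca,\zeta_\cc),\ t_{j,k'}(g;\eta_\ca,\zeta_\cc)\le R^{O(\eps)jk'}.
\end{equation}
If $R^k\le e^{w/2}$, this follows from (R2). Otherwise $e^L\le R^\eps$, and it follows from (R1). We write
$$\mathcal K_{x,y}(x+y)=\sum_\theta\mathcal K_{x,y}[\theta]\,e(\theta(x+y))$$
and split the sum according to whether $\den\theta$ exceeds $M=V^{\sigma/3}$.

\step{Step 2: Small denominators.}
By nonnegativity, these terms contribute at most $M^2\E_t\mathcal K_{x,y}(t)$. Let $q^\flat$ be the product of the prime powers $p^v\,\|\,q$ with $v\geq2$. Write $\pi=\pi^{x,y}$ and put
$$\phi_q(t)=(q^\flat)^\sigma\int\chi_q(z-t)\,d\pi(z).$$
Since $\lcm(\bq)\le\rad(q_1\cdots q_k)\prod_iq_i^\flat$, Lemma \ref{lem:rosenthal} gives $\E\mathcal K_{x,y}\le V^{-\sigma}(4k)^{kD}\|\phi\|_{(\sigma)}^k$. If $(q,r)=1$ and $t$ lies in a class $\ca$ modulo $r$, then
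$$\int\chi_{rq}(z-t)\,d\pi(z)=\E_{\cc\bmod r}\chi_r(\cc-\ca)\int\chi_q(z-t)\,d\pi_\cc(z).$$
By Lemma \ref{lem:local}, we have $(r^\flat)^\sigma\E|\chi_r|\le(2d)^D$, and the last integral has mean square at most $q^{-6\sigma}\sum_{\den\theta=q}|\widehat{\pi_\cc}(\theta)|^2$. Minkowski's inequality and Lemma \ref{lem:level} now give $\|\phi\|_{(\sigma)}\le R^{O(\eps)}\Gamma_R(\pi)$.

Bound the maximum in $\Gamma_R$ by a sum over at most $R^2$ classes. Then \eqref{eq:CS} and \eqref{eq:weak} give
$$\iint\Gamma_R(\pi^{x,y})^{j_0k}\,d\xi\,d\eta\le R^{2+O(\eps)j_0k}.$$
By H\"older's inequality, the small denominators contribute at most $R^{O(\eps)k}M^2V^{-\sigma}$ in total.

\step{Step 3: Large denominators.}
Put $\xi^\bz=\prod_ih(\cdot,z_i)\,\xi$ and $\eta^\bz=\prod_ig(\cdot,z_i)\,\eta$. The total contribution of these terms is
$$\int\sum_{\den\theta>M}\Psi_\bz[\theta]\,\widehat{\xi^\bz}(\theta)\,\widehat{\eta^\bz}(\theta)\,d\zeta^k(\bz).$$
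All the denominators lie in $\CQ_{R^k}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:level}, with $R^k$ in place of $R$, this has size at most
$$R^{O(\eps)k}M^{-\sigma}\int\Sigma(\bz)\,\Gamma_{R^k}(\xi^\bz)\,\Gamma_{R^k}(\eta^\bz)\,d\zeta^k(\bz).$$
We have $\int|(\xi^\bz)_\ca|^{j_0}\,d\zeta^k=t_{j_0,k}(h;\xi_\ca,\zeta)$, and there are at most $R^{2k}$ classes. By \eqref{eq:weak}, both factors $\Gamma_{R^k}$ therefore have $L^{j_0}(\zeta^k)$-norm at most $R^{O(\eps)k}$. Lemma \ref{lem:kernel} and the trivial bound $\Sigma\le R^{O(k)}$ give the same bound for the norm of $\Sigma$ in the exponent $1/(1-2\eps)$. By H\"older's inequality, the large denominators contribute at most $R^{O(\eps)k}M^{-\sigma}$.

Since $M^2V^{-\sigma}\le M^{-\sigma}=V^{-c_0}$, the proposition follows. \qed

\section{Finishing the argument}\label{S:finish}

\subsection{Comparing the model with the polynomial}
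Norms and inner products on $[N]^2$ are now taken with respect to the uniform probability measure. Let $\|F\|_\cut$ be the supremum of $|\E F(x,y)b_1(x)b_2(y)|$ over $1$-bounded $b_1,b_2$. The following inverse theorem places no condition on the roots of $P$.

\begin{theorem}[{Kravitz--Kuca--Leng \cite[Theorem 1.2]{KKL}}]\label{thm:KKL}
Let $a_d$ be the leading coefficient of $P$. There is $C=C_P$ such that the following holds. Let $\delta\in(0,1/10)$ and $N\geq\exp(\log(1/\delta)^C)$, and let $f_0,f_1,f_2$ be $1$-bounded functions supported on $[N]^2$. If
$$\Big|\sum_{x,y}\E_{z\in[(N/a_d)^{1/d}]}f_0(x,y)f_1(x+P(z),y)f_2(x,y+P(z))\Big|\geq\delta N^2,$$
then $\|f_0\|_\cut\geq\exp(-\log(1/\delta)^C)$.
\end{theorem}

Fix suitable parameters with $W$ squarefree and moderate. Let $v_0\le v\le\ell^{O(1)}$, and take $\CC$ and $\omega$ from Lemma \ref{lem:padic}. Let $0<n_*\le N/10$ with $N/n_*$ moderate. Let $\varphi$ be the trapezoid function that equals $1$ on $[n_*/4,2n_*]$ and has support $[n_*/8,3n_*]$. Define
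$$\nu^P(n)=\varphi(n)\omega(n)\sum_{z\geq0:\,P(z)=n}P'(z),\qquad\nu^\CJ=\varphi1_\CC\sum_{q\in\CJ}\chi_q.$$
The circle method gives the following estimate, which is proved in Appendix \ref{A:circle}.

\begin{lemma}\label{lem:circle}
If $Q$ is moderate and $\CJ\supseteq\CQ_Q$ is a set of moderate elements of $\CQ$, then $\|\widehat{\nu^P}-\widehat{\nu^\CJ}\|_\infty\ll Q^{-3\sigma}N$.
\end{lemma}

Given $f_1,f_2:[N]^2\to[0,1]$, extended by zero, and a function $\nu$ on $\Z$, define the dual function
$$\CD\nu(x,y)=\frac1N\sum_n\nu(n)f_1(x+n,y)f_2(x,y+n)\qquad((x,y)\in[N]^2).$$

\begin{proposition}[Comparison]\label{prop:compare}
If $1/\delta\geq1$ is moderate, then there is a set $\CJ\supseteq\CQ_{1/\delta}$ of moderate elements of $\CQ$ such that $\|\CD\nu^P-\CD\nu^\CJ\|_1\le\delta$ for all $f_1,f_2$.
\end{proposition}

\begin{proof}
A character $e(\theta n)=e(\theta(x+n))e(-\theta x)$ can be absorbed into $f_1$ and $f_2$, and these can then be split into nonnegative parts. In all the estimates below, multiplying $\nu$ by a function $\psi$ therefore costs only a constant times the Wiener norm of $\psi$, that is, the total mass of its Fourier transform. The Wiener norms of $\varphi$ and $1_\CC$ are $O(1)$.

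Let $u'=\ell^{O(1)}$ be a large integer, to be chosen last. Extend it to a second list of suitable parameters, with $w'\geq w$ and with $W'$ the least common multiple of $W$ and the primes up to $w'$. Let $\CQ'$ be the corresponding set. Put
$$Q=\exp(2u'^2),\qquad s_0=(W'/W)^{2u'^2},\qquad\CJ=\{rq:r\mid s_0,\ q\in\CQ'_Q\}.$$
Then $\CJ\supseteq\CQ_Q$ and $\sum_{q\in\CJ}\chi_q=\nu_{s_0}\sum_{q\in\CQ'_Q}\chi_q$.

\step{Step 1: The dual function of the model is nearly bounded.}
Fix the residue classes of $x$ and $y$ modulo $W^{v+v_0}s_0$. Let $2\xi$ and $2\eta$ be the uniform probability measures on these classes in $[N]$. Let $2\zeta$ be the probability measure on $[2N]$ proportional to $(1_\CC\nu_{s_0})(z-x-y)$. With $g(y,z)=f_1(z-y,y)$ and $h(x,z)=f_2(x,z-x)$, these form a regular system for the second list of parameters. On the chosen classes, $\CD(1_\CC\sum_\CJ\chi_q)$ is a bounded multiple of $\sum_{q\in\CQ'_Q}K_q$. By Theorem \ref{thm:core}, this sum has $L^2$-norm $O(1)$. Since $0\le K_1^s\le1$, it is also $O(1)$ outside a set of measure $e^{-u'}$. Averaging over the classes and restoring $\varphi$ gives
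\begin{equation}\label{eq:bounded}
\CD\nu^\CJ=O(1)+\mathcal E,\qquad\|\mathcal E\|_1\ll e^{-u'/2}.
\end{equation}
The same construction with $s_0=1$ and the original parameters, together with Theorem \ref{thm:core}(1), gives
\begin{equation}\label{eq:tail}
\|\CD\nu^\CJ-\CD\nu^{\CQ_R}\|_2\ll R^{-c_0/4}\qquad(w\le R\le Q).
\end{equation}

\step{Step 2: Applying the inverse theorem.}
We have $\CD\nu^P=O(1)$, so the real function $F=\CD\nu^P-\CD\nu^\CJ+\mathcal E$ is $O(1)$. For any finitely supported $\nu$, fixing $x+y+n$ and applying Parseval's identity in $x,y$ shows that $\|\CD\nu\|_\cut\le2\|\widehat\nu\|_\infty/N$. Lemma \ref{lem:circle} and \eqref{eq:bounded} thus give $\|F\|_\cut\ll e^{-u'/2}$. By \eqref{eq:tail},
$$\|F\|_2^2\le|\langle F,\CD\nu^P\rangle|+|\langle F,\CD\nu^{\CQ_R}\rangle|+O(R^{-c_0/4}+e^{-u'/2}).$$
The weight $\nu^{\CQ_R}$ has Wiener norm $O(R^2)$. Two applications of the Cauchy--Schwarz inequality bound $\langle F,\CD1\rangle$ by a constant times the box norm of $F$, which is $O(\|F\|_\cut^{1/4})$. So the second term is $O(R^2e^{-u'/8})$.

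For the first term, let $q_2$ be the period of $\omega$, which is moderate and bounds its Wiener norm. The function $\varphi(n)P'(P^{-1}(n))$ is supported on an interval of length $3n_*$ and is $O(N^{1-1/d}/n_*)$-Lipschitz. Its Wiener norm is therefore $O(N^{1-1/d})$. Theorem \ref{thm:KKL} now bounds the first term by $O(q_2\exp(-(u'/3)^{1/C}))$.

Choose a sufficiently large moderate $R$, and then a sufficiently large $u'$. We get $\|F\|_2\le\delta/2$, $\|\mathcal E\|_1\le\delta/2$, and $Q\geq1/\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
Put $\gamma=10^{-11}$, $u=\ell^3$, and $k_0=u^{C_1}$, and take $L_0$ from Theorem \ref{thm:structure}. Set
$$L=L_0^3,\qquad w=L^{3/\eps},\qquad T=w^2.$$
Apply Theorem \ref{thm:structure} with this $T$, and write $B=(\Theta,\lambda,M,W_B,v_B)$.

\step{Step 1: An equidistributed window.}
Put $M_*=e^{-L}M$, and define
$$b(n)=\exp\Big(-\frac{|n|}{M_*}-e^\ell\lambda\sum_{\theta\in\Theta}\|\theta n\|_{\R/\Z}\Big),\qquad\Delta(q)=\frac q{M_*}\sum_{q\mid n}b(n).$$
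By \eqref{eq:volume}, we have $e^{-O(L_0^2)}\le\Delta(W^v)\le3$ whenever $W^v$ is moderate. The functions $e^{-a|t|}$ on $\R$ and $e^{-a\|t\|}$ on $\R/\Z$ are positive definite for $a>0$, and hence so is $b$. Among the residue classes modulo $q$, the zero class therefore has the largest $b$-mass. In particular, $\Delta(q)\le\Delta(q')$ when $q\mid q'$.

Start with $W=\lcm(W_B,\prod_{p\le w}p)$ and $v=v_B+w$. Replace $(W,v)$ by $(W',v+w)$ whenever there is a squarefree multiple $W'\le e^wW$ of $W$ for which this increases $\Delta(W^v)$ by a factor $1+\gamma$. The process stops after $O(L_0^2)$ steps. The final $W$ completes a list of suitable parameters. With $q_1=W^{v+v_0}$, we have
\begin{equation}\label{eq:equi}
\Delta(W^v)\le\Delta(q_1)\le\Delta(q_1q)\le(1+\gamma)\Delta(W^v)\qquad(q\in\CQ_{e^w}).
\end{equation}

Let $\beta$ be the probability measure proportional to $b1_{q_1\Z}$. It has three properties. First, it is at most $e^{O(L_0^2)}$ times the flat measure proportional to $e^{-|n|/M_*}1_{q_1\Z}$. Second, by \eqref{eq:equi}, it gives mass at most $(1+\gamma)/q$ to each class of modulus $q\le e^w$. Third, restrictions of translates of $\beta$ to classes with moduli $q,q'\le e^w$ are smooth for the gauge
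$$(\Theta,\ e^\ell\lambda,\ M_*,\ W\rad(qq'),\ v+w).$$
By the choice of $T$, this gauge is a $2\ell$-refinement of $B$.

\step{Step 2: Choosing the side length.}
Let $\CC$ be the class given by Lemma \ref{lem:padic} for $W$ and $v$. Consider the probability measure proportional to $b1_{W^v\Z}$. By \eqref{eq:equi}, it gives mass at most $(1+\gamma)W^{-v_0}$ to each residue class modulo $q_1$. By \eqref{eq:volume} and \eqref{eq:smooth}, almost all its mass lies on
$$\{n\in W^v\Z:\|n\|_B\le\tau,\ |n|\le e^\ell M_*\}.$$
This set therefore meets more than half of the residue classes modulo $q_1$ in $W^v\Z$, and so its difference set meets all of them. We obtain $n_1\in\CC$ with $\|n_1\|_B\le2\tau$ and $|n_1|\le2e^\ell M_*$.

Let $n_0$ be a multiple of $q_1$ in $[6e^\ell M_*,7e^\ell M_*]$. Dirichlet's theorem gives $1\le i\le e^{O(L_0^2)}$ with $\lambda\sum_\theta\|\theta in_0\|_{\R/\Z}\le\tau$. We also have $in_0/M\le\tau$. Thus $n_*=n_1+in_0$ satisfies
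$$n_*\in\CC,\qquad\|n_*\|_B\le4\tau,\qquad4e^\ell M_*\le n_*\le N/10.$$

\step{Step 3: Choosing the centres.}
Sample $(x_0,y_0)$ from $\mu$, and put
$$\xi=X\beta(\cdot-x_0),\qquad\eta=Y\beta(\cdot-y_0),\qquad\zeta=Z\beta(\cdot-x_0-y_0-n_*).$$
Each of $\iint f\,d\xi\,d\eta$, $\iint g\,d\eta\,d\zeta$, and $\iint h\,d\xi\,d\zeta$ is at most $1$, by Theorem \ref{thm:structure}(3). Each is also an average of $F(x,y)X(x)Y(y)Z(x+y)$ over shifts of $(x_0,y_0)$. Apart from an event of negligible probability, both coordinates of the shift have $\|\cdot\|_B\le6\tau$. Since $\mu$ is $B$-smooth, each integral has expectation at least $1-\gamma-o(1)$. We may therefore fix $(x_0,y_0)$ so that all three are at least $1-4\gamma$.

Now divide $\xi,\eta,\zeta$ by $1+\gamma$. By Step 1, for a class $\ca$ of modulus at most $e^w$, the measure $\xi_\ca$ is at most $X$ times a probability measure to which Theorem \ref{thm:structure}(3) applies. The same is true of $\eta_\ca$ and $\zeta_\ca$, with $Y$ and $Z$ in place of $X$. Hence $(\xi,\eta,\zeta,g,h)$ is regular, and all the hypotheses of Proposition \ref{prop:model} hold.

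\step{Step 4: Counting.}
Choose a moderate $H\geq\exp(2u^2)$ that bounds the three functions $N^2f(x,y)\xi(x)\eta(y)$, $g(y,z)$, and $Nh(x,z)\zeta(z)$. Take $\CJ$ from Proposition \ref{prop:compare} with $\delta=1/(6H^3)$, and then take $G$ from Proposition \ref{prop:model}. Define
\begin{gather*}
f_0(x,y)=H^{-1}N^21_G(x,y)f(x,y)\xi(x)\eta(y),\\
f_1(z-y,y)=H^{-1}g(y,z),\qquad f_2(x,z-x)=H^{-1}Nh(x,z)\zeta(z).
\end{gather*}
These functions take values in $[0,1]$ and are supported on $A$. On the support of $\xi\otimes\eta\otimes\zeta$, the integer $n=z-x-y$ lies in $\CC$. Outside a set of negligible measure we have $|n-n_*|\le3e^\ell M_*$, and so $\varphi(n)=1$. Proposition \ref{prop:model} therefore gives $\langle f_0,\CD\nu^\CJ\rangle\geq2\delta$. By Proposition \ref{prop:compare},
$$\sum_{x,y,n}\nu^P(n)\,1_A(x,y)1_A(x+n,y)1_A(x,y+n)\geq N^3\langle f_0,\CD\nu^P\rangle\geq\delta N^3.$$
The weight $\nu^P$ is $O(N^{1-1/d})$ and is supported on positive values of $P$. Hence $A$ contains $\gg\delta N^{2+1/d}$ nontrivial $P$-polynomial corners. Since $1/\delta$ is moderate, this proves Theorem \ref{thm:count}.

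Theorem \ref{thm:main} follows by taking $\alpha=\exp(-(\log N)^{1/C})$ for large $N$. \qed

\appendix

\section{Almost-periodicity}\label{A:AP}

We prove Lemma \ref{lem:AP}. The proof combines the sifting of Kelley and Meka \cite{KM}, the sampling of Croot and Sisask \cite{CS}, and a local form of Chang's lemma \cite{Ch}, in the manner of \cite{Sa,SS}. Let $\beta_1,\beta_2,\beta_3$ be the measures of the gauges $B^+,B^{++},B^{+++}$. Put $F(b)=\int Y(a+b)\,d\pi_1(a)$, and suppose for a contradiction that $\int F\,d\pi_2>1+\eps'$.

\step{Step 1: Sifting.}
Let $k=H^2$. Then $\int F^k\,d\mu_2\geq e^{-H}(1+\eps')^k$. By \eqref{eq:smooth}, after translating $Y$ we have
$$\iint F(x+y)^k1_{\|y\|_B\le1}\,d\beta_1(x)\,d\beta_2(y)\geq e^{-2H}(1+\eps')^k.$$
Let $\Omega=\{F\geq1+\eps'/2\}$. The integral is still at least $1$ after we insert the factor $1-H1_{x+y\notin\Omega}$. For $\|y\|_B\le1$ we can write
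$$F(x+y)=\int Y(a+x)\frac{\pi_1(a-y)}{\mu_1(a)}\,d\mu_1(a),$$
and the fraction is at most $e^{H+1}$. So $F(x+y)^k1_{\|y\|_B\le1}$ is an average of nonnegative products $U(x)V(y)$ with $\sup U\cdot\sup V\le e^{H^4}$. For one of these products, the modified integral is at least $1$. Normalizing $U\beta_1$ and $V\beta_2$ gives probability measures $\upsilon_i\le e^{H^4}\beta_i$ with $\upsilon_1*\upsilon_2(\Omega)\geq1-1/H$. Define
$$G(x)=\int1_\Omega(x+y)\,d\upsilon_2(y),\qquad\psi(s)=\int G(x+s)\,d\upsilon_1(x),$$
so that $\psi(0)=1-o(1)$.

\step{Step 2: Sampling.}
Put $p=2H^4$ and $n=H^{17}$. Call $\mathbf y\in\Z^n$ \emph{good} if $\frac1n\sum_i1_\Omega(\cdot+y_i)$ is within $H^{-6}$ of $G$ in $L^p(\beta_1)$. By the Marcinkiewicz--Zygmund inequality, a sample from $\upsilon_2^n$ is good with probability at least $1/2$. So the good tuples have $\beta_2^n$-measure at least $\frac12e^{-H^{21}}$. Translating all coordinates by $t$, where $\|t\|_{B^{++}}\le\tau$, changes this measure by a factor at most $2$. By averaging, there is $\mathbf y$ for which the set $\mathcal T$ of such $t$ with $\mathbf y+(t,\dots,t)$ good has $\beta_3(\mathcal T)\geq e^{-H^{22}}$.

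Let $t,t'\in\mathcal T$ and $\|s\|_{B^+}\le1$. The triangle inequality gives $\|G(\cdot+s+t-t')-G(\cdot+s)\|_{L^p(\beta_1)}\le4H^{-6}$. By H\"older's inequality, $|\psi(s+t-t')-\psi(s)|\le8H^{-6}$. Let $\pi$ be $\beta_3$ conditioned on $\mathcal T$. Let $s$ be the sum of $H^5$ independent differences $t-t'$, where $t,t'$ are independent with law $\pi$. Then $\E\psi(s)=1-o(1)$.

\step{Step 3: The large spectrum.}
Let $n_0=H^{23}$ and $\Lambda=\{\theta:|\widehat\pi(\theta)|\geq1/2\}$. Choose $\theta_1,\dots,\theta_j\in\Lambda$, with $j\le n_0$ maximal, such that $|\widehat{\beta_3}|<3^{-n_0}$ at all their nontrivial $\{0,\pm1\}$-combinations. For suitable unimodular $c_i$, the Riesz product $R(t)=\prod_i(1+\frac14\operatorname{Re}(c_ie(\theta_it)))$ satisfies $\int R\,d\beta_3\le2$ and $\int\log R\,d\pi\geq j/16$. Jensen's inequality gives $j/16\le H^{22}+1$, so $j<n_0$.

By maximality, each $\theta\in\Lambda$ is a $\{0,\pm1\}$-combination of the $\theta_i$ plus a frequency $\theta'$ with $|\widehat{\beta_3}(\theta')|\geq3^{-n_0}$. Such a frequency satisfies
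$$|1-e(\theta't)|\le3^{n_0}\|\beta_3-\beta_3(\cdot+t)\|_1\le2\cdot3^{n_0}\|t\|_{B^{+++}}.$$
Form $B'$ from $B^{+++}$ by adjoining the $\theta_i$, multiplying $\lambda$ by $e^{H^{24}}$, and dividing $M$ by $e^{H^{24}}$. This is an $H^{25}$-refinement of $B$. By \eqref{eq:volume}, we have $|1-\widehat{\beta_{B'}}|\le4^{-H^5}$ on $\Lambda$. Hence
\begin{equation}\label{eq:mult}
|\widehat\pi|^{2H^5}\,|1-\widehat{\beta_{B'}}|\le2\cdot4^{-H^5}\quad\text{everywhere}.
\end{equation}

Let $\psi'(s)=\sum_x(G\beta_1^{1/2})(x+s)\,(\upsilon_1\beta_1^{-1/2})(x)$, where $x$ ranges over the support of $\beta_1$. Then $\psi'(s)=e^{\pm\|s\|_{B^+}}\psi(s)$. Also $\|\widehat{\psi'}\|_1\le e^{H^4}$, by the Cauchy--Schwarz inequality and Parseval's identity. Let $t$ have law $\beta_{B'}$, independently of $s$. By \eqref{eq:smooth} and \eqref{eq:mult},
$$\E\psi(s+t)=\E\psi'(s+t)+o(1)=\E\psi'(s)+o(1)=1-o(1).$$
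Since $F\geq(1+\eps'/2)1_\Omega$, some value of $F*\beta_{B'}$ exceeds $1$. But $F*\beta_{B'}$ is an average of translates of $Y*\beta_{B'}\le1$. This contradiction proves the lemma. \qed

\section{Local estimates}\label{A:local}

Let $p$ be any prime and let $v\geq2$. On a residue class $z$ modulo $p^{\lceil v/2\rceil}$, the polynomial $P$ is affine modulo $p^v$. Unless $p^{\lfloor v/2\rfloor}\mid P'(z)$, its values are equidistributed on a coset of a nontrivial subgroup of $\Z/p^v\Z$. Such a class contributes equally to $\nu_{p^v}$ and $\nu_{p^{v-1}}$. Thus
\begin{equation}\label{eq:singular}
\text{only those $z$ with $p^{\lfloor v/2\rfloor}\mid P'(z)$ contribute to }\chi_{p^v}=\nu_{p^v}-\nu_{p^{v-1}}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We may assume that $p$ does not divide the leading coefficient of $P'$. Then $0\le\nu_p\le d$. Each $z$ in \eqref{eq:singular} lies within $p$-adic distance $p^{-v/(3d)}$ of a root of $P'$ in $\overline{\mathbb Q}_p$. These $z$ therefore occupy at most $d$ residue classes modulo $p^{\lceil v/(3d)\rceil}$. This proves (1), and also (2) for $v\geq2$. For $v=1$, part (2) follows from Weil's bound $|\chi_p[\theta]|\le dp^{-1/2}$.

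For (3) we use Bombieri's estimate \cite[Theorem 6]{Bo} in the following form. If an affine curve over $\mathbb F_p$ has degree $\Delta<p$, and a linear function $t$ is nonconstant on each absolutely irreducible component, then the sum of $e(t/p)$ over the $\mathbb F_p$-points of the curve is $O(\Delta^2p^{1/2})$. We may assume that $d^n<p$, since otherwise the required bound is trivial. Write $\chi_p=\nu_p-1$ and expand. For $\theta\ne0$, this expresses $p\psi[\theta]$ as a signed sum of fewer than $2^n$ such exponential sums, over the curves
$$\{(t,(s_i)_{i\in I}):P(s_i)=z_i-t\text{ for }i\in I\},\qquad\emptyset\ne I\subseteq\{1,\dots,n\}.$$
Each curve has degree at most $d^n$, and $t$ has finite fibres on it. This gives the first bound in (3).

The coefficient $\psi[0]$ has mean zero because $\chi_p$ does. Its mean square is $\E\varrho^n$, where $\varrho(t)=\E_z\chi_p(z)\chi_p(z+t)$. This vanishes for $n=1$. For $n\geq2$ it is at most $d^{2n-4}\sum_\theta|\chi_p[\theta]|^4\le d^{2n}/p$.
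\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:padic}]
By the Chinese Remainder Theorem, it suffices to treat $W=p$, with constants independent of $p$. By intersectivity and compactness, $P$ has a root $z_p\in\Z_p$. Let $m$ be its multiplicity, and put $a=P^{(m)}(z_p)/m!$. The $p$-adic integer $a$ is a nonzero root of an integer polynomial that depends only on $P$, so its valuation is $O(1)$. Let $j=\lceil v/m\rceil$. If $v_0$ is large, then
$$P(z_p+p^jt)=ap^{jm}G(t),\qquad G\in\Z_p[t],\qquad G\equiv t^m\pmod{p^{2d+1}}.$$
By Hensel's lemma at $t=1$, the polynomial $G$ takes every value in $1+p^{2d+1}\Z_p$. Let $\CC$ be the class of $ap^{jm}$ modulo $p^{v+v_0}$. For large $v_0$, each $n\in\CC$ lies in $P(\Z_p)$ and has valuation between $v$ and $2v$. In particular, $\nu_{p^i}(n)\geq1$ for all $i$.

The resultant of $P(z)-n$ and $P'(z)$ is a nonzero integer polynomial in $n$. For $n\in\CC$ its lowest-order term dominates $p$-adically, so its valuation is $O(v)$. By \eqref{eq:singular}, there is an integer $C=C_P$ such that $\chi_{p^i}$ vanishes on $\CC$ for $i>Cv$. We may take $\omega=1/\nu_{p^{Cv}}$ on $\CC$ and $\omega=0$ elsewhere.
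\end{proof}

\section{Fourier approximation of the polynomial weight}\label{A:circle}

\begin{proof}[Proof of Lemma \ref{lem:circle}]
Let $Q_*$ be a sufficiently large moderate number. Suppose first that $|\theta-b|\le Q_*/N$ for a rational $b$ with $\den b\le Q_*$. Let $q$ be the part of $\den b$ coprime to $W$. By Lemma \ref{lem:padic} and the Chinese Remainder Theorem,
$$\mathfrak s:=\E_z\omega(P(z))e(bP(z))=\E_n1_\CC(n)\chi_q(n)e(bn).$$
Put $I=\int_\R\varphi(t)e((\theta-b)t)\,dt$. Split the sums defining the two Fourier transforms into residue classes of moderate modulus, and compare them with integrals. Up to negligible multiples of $N$, we get
$$\widehat{\nu^P}(\theta)=\mathfrak sI,\qquad\widehat{\nu^\CJ}(\theta)=1_{q\in\CJ}\,\mathfrak sI.$$
If $q\notin\CJ$, then $q>Q$, and so $|\mathfrak s|\le Q^{-3\sigma}$ by Lemma \ref{lem:local}(2).

Now suppose that there is no such $b$. The function $1_\CC\sum_\CJ\chi_q$ is a sum of moderately many characters, with moderate denominators and $1$-bounded coefficients. We also have $\widehat\varphi(\theta')\ll1/\|\theta'\|_{\R/\Z}$. Hence $|\widehat{\nu^\CJ}(\theta)|\le N/Q$ if $Q_*$ is large enough.

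Suppose that $|\widehat{\nu^P}(\theta)|>N/Q$. Expand $\omega$ in characters modulo its period $q_2$, and sum by parts. We find an integer $a$, a length $Z\ll N^{1/d}$, and $\delta\gg1/(q_2Q)$ with
$$\Big|\sum_{0\le z\le Z}e\big((\theta+a/q_2)P(z)\big)\Big|\geq\delta N^{1/d}.$$
Weyl's inequality, in the form of \cite[Proposition 4.3]{GT}, then gives a positive integer $r\ll\delta^{-O(1)}$ with $\|r(\theta+a/q_2)\|_{\R/\Z}\ll\delta^{-O(1)}/N$. For large enough $Q_*$, this contradicts our assumption on $\theta$.
\end{proof}

\end{document}
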